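\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mdframed,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\mc}{\mathcal}
\newcommand{\ol}{\overline}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\pmo}{\{-1,1\}}

\title{Hardness of Learning Two Halfspaces using Polytopes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Blum and Rivest (NIPS 1988) proved that an intersection of two halfspaces is NP-hard to learn using two halfspaces. Alekhnovich et al.\ (FOCS 2004) and Khot and Saket (STOC 2008) extended this to hypotheses made of any constant number of halfspaces. It remained open whether the problem becomes tractable when the learner may output an intersection of as many halfspaces as it has time to write down. We show that it does not, even over the Boolean cube and when the two target halfspaces are majorities. Specifically, for every constant $\eta\in(0,1)$, given a sampler for a distribution on $\pmo^n\times\{0,1\}$, the following cases are NP-hard to distinguish.
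\begin{itemize}
\item YES Case. An intersection of two majorities labels every point correctly.
\item NO Case. Every intersection of at most $\exp\big(2^{(\log n)^{1-\eta}}\big)$ halfspaces has error greater than $n^{-\eta}$.
\end{itemize}
Under the randomized Exponential Time Hypothesis we further show that, for an absolute constant $c>0$, no learner that outputs an intersection of halfspaces runs in time $\poly(2^{n^c},1/\eps)$. This is optimal apart from the value of $c$.
\end{abstract}

\section{Introduction}

A \emph{halfspace} is a set $\{x: b+\langle c,x\rangle\ge 0\}$. We call an intersection of at most $M$ halfspaces an \emph{$M$-polytope}, whether or not it is bounded. A single halfspace can be learnt in the PAC model~\cite{Val84} by linear programming. The next case, an intersection of two halfspaces, is among the oldest test problems of learning theory. It is also the problem of training a threshold network with two hidden units and an {\sf AND} gate at the output.

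Megiddo~\cite{Meg88} and Blum and Rivest~\cite{BR92} showed that fitting two halfspaces to a sample is NP-complete. The natural response is to give the learner more halfspaces than the target has. Alekhnovich et al.~\cite{ABFKP08} proved that an intersection of any constant number of them does not help. Khot and Saket~\cite{KS11} ruled out even weak learning by arbitrary functions of constantly many halfspaces, and Ghoshal and Saket~\cite{GS19} did so when the target is just a $2$-clause CNF.

However, an efficient learner can afford $n^C$ halfspaces in dimension $n$, for any constant $C$, and in this range the instances above can become easy. Those of~\cite{BR92} are fitted by $n$ halfspaces. A $2$-clause CNF can be learnt by a CNF of polynomial size~\cite{BS90}, and hence by a polytope. To our knowledge the following question was open:
\begin{equation}\label{eq:question}
\text{Can an intersection of two halfspaces be efficiently learnt using polytopes?}
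\end{equation}
Formally, a \emph{polytope learner} is given $n$, $\eps$, and random examples from an arbitrary distribution, labeled by the target. With probability at least $3/4$ it must output a list of halfspaces with rational coefficients whose intersection has error at most $\eps$. The length of the list is limited only by the running time.

We show that the answer to \eqref{eq:question} is no, unless $\mathrm{NP}=\mathrm{RP}$. A \emph{majority} is a halfspace $\{x:\sum_{i\in S}x_i\ge0\}$ with $S\subseteq[n]$.

\begin{theorem}\label{thm:np}
Fix $\eta\in(0,1)$. Given a circuit of size $\poly(n)$ that samples a distribution $\mc D$ on $\pmo^n\times\{0,1\}$, the following cases are NP-hard to distinguish.
\begin{itemize}
\item \textnormal{YES Case:} Some intersection of two majorities has error $0$ on $\mc D$.
\item \textnormal{NO Case:} Every $\exp\big(2^{(\log n)^{1-\eta}}\big)$-polytope has error greater than $n^{-\eta}$ on $\mc D$.
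\end{itemize}
\end{theorem}

The number of halfspaces in the NO case exceeds every quasi-polynomial. The distribution has to be given succinctly, since any explicit sample on the cube can be fitted with one halfspace per negative point. For explicit samples we get every fixed polynomial.

\begin{corollary}\label{cor:pac}
Unless $\mathrm{NP}=\mathrm{RP}$, intersections of two majorities have no polytope learner running in time $\poly(n,1/\eps)$. Moreover, for every constant $C$, it is NP-hard under randomized reductions to distinguish samples in $\pmo^n\times\{0,1\}$ that are consistent with an intersection of two majorities from those consistent with no $n^C$-polytope.
\end{corollary}

Our second theorem bounds the running time. We use the randomized Exponential Time Hypothesis (ETH) in the form that 3SAT with $N$ clauses has no bounded-error algorithm running in time $2^{o(N)}$~\cite{IPZ01}.

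\begin{theorem}\label{thm:eth}
Assume the randomized ETH. There is an absolute constant $c>0$ such that intersections of two majorities have no polytope learner running in time $\poly(2^{n^c},1/\eps)$.
\end{theorem}

The recent algorithm of Alman, Patel and Servedio~\cite{APS26} can be adapted to output a polytope in time $\poly(2^{\sqrt n\log n},1/\eps)$, as we check in Appendix~\ref{app:upper}. So under the randomized ETH the complexity of learning two halfspaces using polytopes is $2^{n^{\Theta(1)}}$. In contrast, two majorities can be learnt in time $n^{O(\log n)}$ using polynomial thresholds~\cite{KOS04}.

Our results have two limitations. They concern polytope hypotheses, and leave the complexity of learning with unrestricted hypotheses open. They also concern PAC learning to small error, and so do not subsume the weak learning results of~\cite{KS11,GS19}.

\subsection{Other Related Work}

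Hardness against polytopes of arbitrary polynomial size was known when the \emph{target} has an unbounded number of halfspaces. It follows from the hardness of learning DNFs using unions of halfspaces~\cite{ABFKP08}; see also~\cite{GKKN18} on approximating the smallest consistent polytope. Under cryptographic assumptions, hardness for unrestricted hypotheses is known for targets with $n^{\Omega(1)}$ halfspaces~\cite{KS09}, $\omega(\log\log n)$ halfspaces~\cite{Tie24}, and $\omega(1)$ halfspaces~\cite{DV21}. These results give no superpolynomial bound for a fixed number of halfspaces.

For two halfspaces there are unconditional lower bounds on threshold degree~\cite{She13} and dimension complexity~\cite{BJ26}. They constrain linear classifiers over a fixed feature map and do not apply to polytopes. The first $2^{o(n)}$-time learner is that of~\cite{APS26}. Lu~\cite{Lu26} improved its running time to $2^{O(\sqrt n)}$, with a majority vote as the hypothesis.

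\subsection{Overview of the Reduction}

We start from a gap version of maximizing the Euclidean norm subject to linear inequalities. In the YES case the inequalities have a Boolean solution $s$ with $k$ ones among certain designated coordinates. In the NO case every fractional solution is spread out, with squared norm at most $\delta k$ on those coordinates. The connection between such problems and low-error proof systems goes back to Feige and Lov\'asz~\cite{FL92} and Bellare and Rogaway~\cite{BR95}; see also~\cite{Bri02}.

The first step of the reduction produces real vectors, which we call \emph{templates}. A template is the coefficient vector of a pair of polynomials $(P,Q)$, and the intended halfspaces are $P(s)\ge0$ and $Q(s)\ge0$. The positive templates are products of the given inequalities with monomials, as in the Sherali--Adams hierarchy~\cite{SA90}. The main new ingredient is the family of negative templates. There are exponentially many of them, and which of the two halfspaces rejects a given one is decided by a signed majority of all the designated coordinates of $s$. In the NO case, a halfspace that contains the positive templates rejects only an exponentially small fraction of the negative ones.

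The second step moves to the cube. This needs care, because a small subset of the cube is always cut out by a small polytope. We hide each template in a large amount of noise and couple all the templates through the \emph{same} noise. Comparing halfspaces pointwise under shared noise is a technique of Ghoshal and Saket~\cite{GS19}, who take a union bound over constantly many halfspaces. To handle exponentially many we use Kane's sensitivity bound~\cite{Kan14}. We derive anti-concentration from it in the manner of O'Donnell, Servedio and Tan~\cite{OST19}, using the head--tail decomposition of~\cite{Ser07} and the random blocks of~\cite{Per04}.

\subsection{Simplified Distribution and Sketch of Analysis}

Suppose that all coordinates are designated. For a random sign vector $y$, let $z=\langle y,s\rangle/\sqrt k$, viewed as a linear form in $s$. The negative template is the pair
\[
P_y=-1-z(z-1)^2,\qquad P_{-y}=-1+z(z+1)^2 .
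\]
For every real $z$ at least one of the two is at most $-1$, which gives completeness. On the other hand, for Boolean $s$ with $k$ ones we have $\E_y z=\E_y z^3=0$ and $\E_y z^2=1$. So \emph{both} polynomials have mean $+1$.

A homogeneous halfspace in the coefficients of one polynomial is a linear functional $L$ on polynomials, which we normalize by $L(1)=1$. After making $P_y$ multilinear, $L(P_y)$ equals $1$ plus a cubic polynomial in $y$ with mean zero. The coefficients of this cubic are given by the moments $L(s_i)$, $L(s_is_j)$ and $L(s_is_js_l)$. In the NO case the positive templates force these moments to be spread out, and the part of degree $j$ has standard deviation $O(\delta^{j/2})$. By hypercontractivity, $L(P_y)<0$ with probability $e^{-\Omega(1/\delta)}$. Hence $e^{\Omega(1/\delta)}$ halfspaces are needed. The actual reduction applies this to $s^{\otimes r}$, which replaces $\delta$ by $\delta^r$.

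\subsection{Organization}

Section~\ref{sec:prelim} collects the tools and states the hardness of our starting problem. Section~\ref{sec:red} gives the reduction and derives the main results from its guarantees. These guarantees are proved in Sections~\ref{sec:comp} and~\ref{sec:sound}. Section~\ref{sec:round} proves the rounding lemma used for soundness, and Section~\ref{sec:systems} proves the hardness of the starting problem.

\section{Preliminaries}\label{sec:prelim}

We allow the coefficient vector of a halfspace to be zero. Norms of functions on $\pmo^t$ are taken under the uniform distribution. The \emph{sensitivity} of a function at a point is the number of coordinates whose flip changes its value.

\begin{theorem}[Hypercontractivity, see~\cite{OD14}]\label{thm:hyper}
If $f:\pmo^t\to\R$ has degree at most $j$ and $p\ge2$, then $\|f\|_p\le(p-1)^{j/2}\|f\|_2$.
\end{theorem}

\begin{theorem}[Kane~\cite{Kan14}]\label{thm:kane}
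For $M\ge2$, the indicator of an $M$-polytope has expected sensitivity $O(\sqrt{t\log M})$ at a uniform point of $\pmo^t$.
\end{theorem}

Besides Hoeffding's inequality, we use two tail bounds for a sum $Z$ of independent variables.
\begin{itemize}
\item (Chernoff) If the summands lie in $[0,B]$, then $\Pr[Z\le \E Z/2]\le \exp(-\E Z/(8B))$.
\item (Bernstein) If the summands have mean zero and lie in $[-B,B]$, then
\[
\Pr[|Z|>\sigma]\le2\exp\big(-\sigma^2/(2\E Z^2+2B\sigma/3)\big).
\]
\end{itemize}

\begin{lemma}\label{lem:fourth}
Let $\zeta_j\in\pmo$ be independent with means $\beta_j\in[-\frac12,\frac12]$, and let $Z=\sum_jc_j(\zeta_j-\beta_j)$. Then $\Pr[Z\le0]\ge\frac1{12}$ and $\Pr[Z^2\ge\frac12\E Z^2]\ge\frac1{12}$.
\end{lemma}
\begin{proof}
We may assume $\E Z^2=1$. Since $\E(\zeta_j-\beta_j)^4=(1-\beta_j^2)(1+3\beta_j^2)\le3(1-\beta_j^2)^2$, we have $\E Z^4\le3$. The second bound is now the Paley--Zygmund inequality. H\"older's inequality gives $\E|Z|\ge1/\sqrt3$, and $\frac12\E|Z|=\E\max(-Z,0)\le\Pr[Z\le0]^{1/2}$ gives the first.
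\end{proof}

\subsection{Spread Systems}

\begin{definition}
A \emph{system} $\mc S=(m,W,k,\mc G)$ consists of variables $s_1,\dots,s_m$, a set $W\subseteq[m]$, an integer $1\le k\le m$, and a list $\mc G$ of at most $2^m$ affine functions $g(s)=g_0+\sum_ig_is_i$. All the $g_i$, including $g_0$, are rationals in $[-1,1]$. The list contains $s_i$ and $1-s_i$ for every $i$.
\begin{itemize}
\item $\mc S$ is \emph{satisfiable} if some $s\in\{0,1\}^m$ has $\sum_{i\in W}s_i=k$ and $g(s)\ge0$ for all $g\in\mc G$.
\item $\mc S$ is \emph{$\delta$-spread} if every $\mu\in[0,1]^m$ with $g(\mu)\ge-1/m$ for all $g\in\mc G$ has $\sum_{i\in W}\mu_i^2\le\delta k$.
\end{itemize}
\end{definition}

The next theorem is proved in Section~\ref{sec:systems}.

\begin{theorem}\label{thm:systems}
There are deterministic reductions from 3SAT with $N$ clauses, $N$ sufficiently large, to systems with $m=N^{O(1)}$ variables. They map satisfiable formulas to satisfiable systems and unsatisfiable formulas to $\delta$-spread systems with $\delta\ge1/k$. Either of the following sets of parameters can be achieved.
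\begin{itemize}
\item[(a)] For any fixed $\eta\in(0,1)$: the running time and $|\mc G|$ are $N^{O(1)}$, and $\delta=2^{-\Omega((\log N)^{1-\eta})}$.
\item[(b)] For some $q=\Theta(N^{1/3})$: the running time and $|\mc G|$ are $q^{O(q)}$, and $\delta=q^{-1/5}$.
\end{itemize}
\end{theorem}

\section{Hardness Reduction}\label{sec:red}

\begin{theorem}\label{thm:red}
There is an absolute constant $\delta_0>0$ such that the following holds for every fixed even $r\ge2$. Given a system $\mc S$, one can compute in polynomial time a number $\eps_0\ge 1/(|\mc G|\,m^{O(r)})$ and a circuit sampling a distribution $\mc D$ on $\pmo^n\times\{0,1\}$, where $n=m^{O(r)}$, with these properties.
\begin{itemize}
\item \textbf{Completeness:} If $\mc S$ is satisfiable, an intersection of two majorities has error $0$ on $\mc D$.
\item \textbf{Soundness:} If $\mc S$ is $\delta$-spread and $1/k\le\delta\le\delta_0$, every $\exp(\delta^{-r}/1000)$-polytope has error greater than $\eps_0$ on $\mc D$.
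\end{itemize}
\end{theorem}

Note that the bound on the dimension does not depend on $|\mc G|$. We first deduce the main results.

\begin{proof}[Proof of Theorem~\ref{thm:np}]
Apply Theorem~\ref{thm:systems}(a) with $\eta/2$ in place of $\eta$, and then Theorem~\ref{thm:red} with $r=2$. Append coordinates fixed to $1$ until $n\ge N$ and $n^{-\eta}\le\eps_0$. This affects neither case, and $n=N^{O(1)}$. For large $N$ we have $\delta^{-2}/1000=2^{\Omega((\log N)^{1-\eta/2})}\ge2^{(\log n)^{1-\eta}}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:pac}]
Take $\mc D$ from Theorem~\ref{thm:np}. Run the learner with $\eps=1/(4n)$, stopping it at its time bound, and estimate the error of its output on $O(n)$ fresh examples. In the YES case the error is at most $1/(4n)$ with probability at least $3/4$. In the NO case any polytope it outputs has polynomially many halfspaces, and so has error above $1/n$. Thus $\mathrm{NP}\subseteq\mathrm{BPP}$, which implies $\mathrm{NP}=\mathrm{RP}$.

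For the second statement, draw $\lceil n^{C+4}\rceil$ examples from $\mc D$. In the YES case they are always consistent with the two majorities. Halfspaces define $2^{O(n^2)}$ subsets of the cube, so $n^C$-polytopes define $2^{O(n^{C+2})}$. In the NO case each of these is consistent with the sample with probability at most $\exp(-n^{C+3})$, and a union bound applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:eth}]
Apply Theorem~\ref{thm:systems}(b), and then Theorem~\ref{thm:red} with $r=10$. This gives $\eps_0\ge q^{-O(q)}$, $\delta^{-r}=q^2$, and $n\le N^A$ for an absolute constant $A$. Put $c=1/(4A)$, so that $n^c\le q$ for large $N$. A learner with running time $\poly(2^{n^c},1/\eps)$, called with $\eps=\eps_0/4$, can be stopped after $q^{O(q)}$ steps. Its output therefore has fewer than $\exp(q^2/1000)$ halfspaces. Estimating its error on $O(1/\eps_0)$ fresh examples decides the formula with bounded error. The total time is $q^{O(q)}=2^{o(N)}$.
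\end{proof}

We now construct $\mc D$.

\medskip\noindent\emph{Coordinate set.}
Let $\Omega$ be the set of words of length at most $3r$ over the alphabet $[m]$, including the empty word $\emptyset$. Let $e_w$, $w\in\Omega$, be the standard basis of $\R^\Omega$. For $s\in\R^m$ and $w=i_1\cdots i_j$ put $s_w=s_{i_1}\cdots s_{i_j}$. We view $P\in\R^\Omega$ as the polynomial $P(s)=\sum_wP_ws_w$. Templates are vectors in $\R^\Omega\times\R^\Omega=\R^d$, where $d=2|\Omega|$. Set
\begin{equation}\label{eq:params}
\Gamma=13r\,m^{3r},\qquad\lambda=\frac1{2\Gamma},\qquad\rho=m^{-7r},\qquad\tau=\frac{\rho\lambda}{8d}.
\end{equation}

\medskip\noindent\emph{Positive templates.}
For $g\in\mc G$ and a word $w$ of length less than $3r$, let
\[
[w,g]=g_0e_w+\sum_{i=1}^mg_ie_{wi},\qquad\text{so that}\qquad[w,g](s)=s_w\,g(s).
\]
The list $\mc P$ consists of $0$ and all the vectors $([w,g],0)$ and $(0,[w,g])$. Put $\eps_0=1/(1000|\mc P|)$.

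\medskip\noindent\emph{Negative templates.}
Let $U=W^r$ be the set of words of length $r$ over $W$, and let $\kappa=k^r$, which is a perfect square. For $y\in\pmo^U$ and $j\in\{1,2,3\}$ define
\[
T_j^y=\kappa^{-j/2}\sum_{\substack{(u_1,\dots,u_j)\in U^j\\ \text{pairwise distinct}}}y_{u_1}\cdots y_{u_j}\,e_{u_1\cdots u_j},
\]
where $u_1\cdots u_j$ denotes concatenation. The negative template $\nu_y$ is given by
\begin{equation}\label{eq:neg}
P_y=e_\emptyset-(4-2/\kappa)\,T_1^y+2\,T_2^y-T_3^y,\qquad \nu_y=\lambda\,(P_y,P_{-y}).
\end{equation}
All templates, positive and negative, lie in $[-1,1]^d$.

\medskip\noindent\emph{Point-label distribution.}
Each of the $d$ coordinates is represented by a block of $R$ bits. Here $R$ is the least multiple of the integer $4/(\rho\lambda)$ with $2d\exp(-R\tau^2/2)\le\eps_0$. Since $|\mc G|\le2^m$, we have $R=m^{O(r)}$. There are also $h=R\rho\lambda/4$ constant bits, so $n=dR+h$. The distribution is given in Figure~\ref{fig:dist}.

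\begin{figure}[ht]
\begin{mdframed}
\begin{enumerate}
\item Choose the label $a\in\{0,1\}$ uniformly. If $a=1$, let $v$ be uniform in $\mc P$. If $a=0$, let $v=\nu_y$ for a uniform $y\in\pmo^U$.
\item Choose the \emph{noise} $(J,\xi)$. The set $J\subseteq[dR]$ contains each position independently with probability $\rho$, and $\xi\in\pmo^{dR}$ is uniform.
\item Define $X(v)\in\pmo^{dR}$ as follows. For $j\notin J$, let $X(v)_j=\xi_j$. For $j\in J$ in block $i$, let $X(v)_j$ be an independent random sign with mean $v_i/2$.
\item If for every $i$ the average of block $i$ is within $\tau$ of $\rho v_i/2$, output $(X(v),1^h)$ with label $a$. Otherwise output $1^n$ with label $1$.
\end{enumerate}
\end{mdframed}
\caption{Distribution $\mc D$}\label{fig:dist}
\end{figure}

The circuit performs the test in Step 4 exactly. It uses dyadic approximations of the probabilities in Steps 1--3, with total variation error at most $\eps_0$. Let $\mc D'$ be the ideal distribution of $((X(v),1^h),a)$, with exact probabilities and no test. The average of block $i$ has expectation $\rho v_i/2$, so by Hoeffding's inequality the test fails with probability at most $\eps_0$. Hence
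\begin{equation}\label{eq:tv}
d_{\mathrm{TV}}(\mc D,\mc D')\le2\eps_0 .
\end{equation}

\section{Completeness}\label{sec:comp}

Let $s\in\{0,1\}^m$ satisfy $\mc S$. Both halves of every positive template are nonnegative at $s$.

For a negative template, put $t_j=T_j^y(s)$ and $z=t_1$. Exactly $\kappa$ of the numbers $y_us_u$, $u\in U$, are $\pm1$, and the rest are $0$. Expanding the square and the cube of their sum gives
\[
z^2=t_2+1,\qquad z^3=t_3+(3-2/\kappa)\,z .
\]
Substituting into \eqref{eq:neg},
\[
P_y(s)=-1-z+2z^2-z^3=-1-z(z-1)^2 .
\]
Replacing $y$ by $-y$ negates $z$. So $P_y(s)\le-1$ if $z\ge0$, and $P_{-y}(s)\le-1$ if $z\le0$. In either case one half of $\nu_y$ is at most $-\lambda$ at $s$.

Index the blocks by pairs $(i,w)\in\{1,2\}\times\Omega$. For $i\in\{1,2\}$, let $S_i$ consist of the $h$ constant bits and all bits in the blocks $(i,w)$ with $s_w=1$. Suppose that $x$ arises from a template $v=(v^1,v^2)$ and passes the test. Then
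\[
\Big|\frac1R\sum_{j\in S_i}x_j-\Big(\frac\rho2\,v^i(s)+\frac{\rho\lambda}4\Big)\Big|\le d\tau=\frac{\rho\lambda}8 .
\]
Thus the sum over $S_i$ is positive if $v^i(s)\ge0$, and negative if $v^i(s)\le-\lambda$. The intersection of the majorities on $S_1$ and $S_2$ therefore labels $x$ correctly. It also contains $1^n$, so its error on $\mc D$ is $0$.

\section{Soundness Analysis}\label{sec:sound}

Assume that $\mc S$ is $\delta$-spread with $1/k\le\delta\le\delta_0$, where $\delta_0$ is sufficiently small. We need two lemmas. The first concerns templates.

\begin{lemma}\label{lem:onehalf}
If a halfspace in $\R^d$ contains $\mc P$, then it excludes $\nu_y$ with probability at most $2\exp(-\delta^{-r}/400)$ over a uniform $y$.
\end{lemma}

The second says that a polytope rarely distinguishes the bits in $J$ from their means.

\begin{lemma}[Rounding]\label{lem:round}
Let $\ell$ be a sufficiently large integer, $0<\rho\le\ell^{-7}$, and $\beta\in[-\frac12,\frac12]^{n'}$. Let $K\subseteq\R^{n'}$ be an $e^\ell$-polytope. Let $J\subseteq[n']$ contain each position independently with probability $\rho$, and let $\xi\in\pmo^{n'}$ be uniform. Outside $J$, let $X$ and $\ol X$ both equal $\xi$. For $j\in J$, let $\ol X_j=\beta_j$, and let $X_j$ be an independent random sign with mean $\beta_j$. Then
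\begin{itemize}
\item[(a)] $\Pr[\ol X\notin K]\le12\Pr[X\notin K]$;
\item[(b)] $\Pr[\ol X\in K\text{ and }X\notin K]=O(\ell^{-1/2})$, with an absolute implied constant.
\end{itemize}
\end{lemma}

\noindent\textbf{Proof of soundness.}
Put $\ell=\lceil\delta^{-r}/1000\rceil$. Since $\delta\ge1/m$, we have $\ell\le m^r$ and so $\rho\le\ell^{-7}$. Suppose that an $e^\ell$-polytope $K$ has error at most $\eps_0$ on $\mc D$. By \eqref{eq:tv} its error on $\mc D'$ is at most $3\eps_0$. Fixing the constant bits, we regard $K$ as a polytope in $\R^{dR}$.

For $v\in\R^d$, let $\ol X(v)$ equal $\xi$ outside $J$, and equal $v_i/2$ on the positions of $J$ in block $i$. We use the same noise $(J,\xi)$ for all $v$. By Lemma~\ref{lem:round}(a),
\[
\Pr_{J,\xi}\big[\exists v\in\mc P:\ \ol X(v)\notin K\big]\le12\sum_{v\in\mc P}\Pr[X(v)\notin K]\le12\cdot2|\mc P|\cdot3\eps_0<0.1 .
\]
Fix a noise outside this event. The map $v\mapsto\ol X(v)$ is affine, so $\{v:\ol X(v)\in K\}$ is an $e^\ell$-polytope in $\R^d$, and it contains $\mc P$. By Lemma~\ref{lem:onehalf} and a union bound, it excludes $\nu_y$ with probability at most $2\exp(\ell-\delta^{-r}/400)\le0.1$. Since $y$ is independent of the noise, $\Pr[\ol X(\nu_y)\in K]\ge0.8$.

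Applying Lemma~\ref{lem:round}(b) for each $y$ gives $\Pr[X(\nu_y)\in K]\ge0.7$. So $K$ has error at least $0.35>3\eps_0$ on $\mc D'$, a contradiction. This proves Theorem~\ref{thm:red}, given the two lemmas. \qed

\subsection{Proof of Lemma~\ref{lem:onehalf}}

We first show that the positive templates force the coefficients of the halfspace to be spread out.

\begin{claim}\label{cl:norms}
Let $b\ge0$ and $L\in\R^\Omega$ satisfy $\langle L,[w,g]\rangle\ge-b$ for all $g\in\mc G$ and all words $w$ of length less than $3r$. Put $\Lambda=L_\emptyset+\Gamma b$ and $N_j=\big(\sum_{w\in W^j}L_w^2\big)^{1/2}$. Then $N_j\le(\delta k)^{j/2}\Lambda$ for $0\le j\le3r$. In particular $\Lambda\ge0$.
\end{claim}
\begin{proof}
Fix $w$ of length less than $3r$. The functions $s_i$ and $1-s_i$ in $\mc G$ give
\begin{equation}\label{eq:box}
-b\le L_{wi}\le L_w+b\qquad\text{for all }i\in[m].
\end{equation}
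We show that
\begin{equation}\label{eq:step}
\Big(\sum_{i\in W}L_{wi}^2\Big)^{1/2}\le\sqrt{\delta k}\,|L_w|+3m^3b .
\end{equation}
If $L_w\le m(m+1)b$, then \eqref{eq:box} gives $|L_{wi}|\le3m^2b$ for all $i$, and \eqref{eq:step} follows.

Otherwise $L_w>0$, and we put $\mu_i=L_{wi}/L_w$. Then $g(\mu)\ge-b/L_w$ for all $g\in\mc G$. Let $\mu'$ be the point of $[0,1]^m$ nearest to $\mu$. By \eqref{eq:box}, $\|\mu-\mu'\|_\infty\le b/L_w$. Hence $g(\mu')\ge-(m+1)b/L_w\ge-1/m$ for all $g$, and so $\sum_{i\in W}(\mu_i')^2\le\delta k$. The left side of \eqref{eq:step} is therefore at most $\sqrt{\delta k}\,L_w+\sqrt m\,b$. This proves \eqref{eq:step}.

Taking the $\ell_2$ norm of \eqref{eq:step} over $w\in W^j$ gives $N_{j+1}\le\sqrt{\delta k}\,N_j+3m^{3+j/2}b$. Since $\delta k\ge1$ and $3+3r/2\le3r$, induction gives
\[
N_j\le(\delta k)^{j/2}\big(|L_\emptyset|+9r\,m^{3r}b\big)\qquad(0\le j\le 3r).
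\]
Finally, \eqref{eq:box} implies $L_\emptyset\ge-2b$, so $|L_\emptyset|\le L_\emptyset+4b$. The claim follows from the choice of $\Gamma$ in \eqref{eq:params}.
\end{proof}

Let $L$ be as in the claim. By \eqref{eq:neg}, $\langle L,P_y\rangle=L_\emptyset+f(y)$, where
\[
f=-(4-2/\kappa)f_1+2f_2-f_3,\qquad f_j(y)=\langle L,T_j^y\rangle .
\]
The function $f_j$ is multilinear and homogeneous of degree $j$. Each of its Fourier coefficients is $\kappa^{-j/2}$ times a sum of $j!$ entries $L_w$ with $w\in W^{rj}$, and no entry is used twice. By Cauchy--Schwarz and Claim~\ref{cl:norms},
\[
\|f_j\|_2^2\le j!\,\kappa^{-j}N_{rj}^2\le j!\,\delta^{rj}\Lambda^2 .
\]
Let $p=\delta^{-r}/400\ge2$. Since $\max\{4,2\sqrt{2!},\sqrt{3!}\}=4$, Theorem~\ref{thm:hyper} gives
\[
\|f\|_p\le4\Lambda\sum_{j=1}^3(p\,\delta^r)^{j/2}\le\frac{4\Lambda}{19}\le\frac\Lambda e .
\]
By Markov's inequality, $\Pr[|f(y)|>\Lambda]\le e^{-p}$. This also holds if $\Lambda=0$, since then $f=0$.

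Now write the given halfspace as $H\ge0$, where $H(v^1,v^2)=b+\langle L,v^1\rangle+\langle L',v^2\rangle$. It contains $\mc P$, so $b\ge0$ and both $L$ and $L'$ satisfy the hypothesis of Claim~\ref{cl:norms}. Define $\Lambda'$ and $f'$ from $L'$ as above. Since $2\lambda\Gamma=1$,
\[
H(\nu_y)=\lambda\big(\Lambda+f(y)\big)+\lambda\big(\Lambda'+f'(-y)\big).
\]
Both terms are nonnegative except with probability at most $2e^{-p}$. \qed

\section{Rounding to the Cube}\label{sec:round}

This section proves Lemma~\ref{lem:round}. Write $K=\bigcap_H\{H\ge0\}$, where $H$ ranges over at most $e^\ell$ affine functions.

For part (a), fix $(J,\xi)$ with $\ol X\notin K$, and choose $H$ with $H(\ol X)<0$. Lemma~\ref{lem:fourth}, applied to $Z=H(X)-H(\ol X)$, shows that $H(X)<0$ with conditional probability at least $1/12$. Averaging over $(J,\xi)$ proves (a).

For part (b), we may assume $n'>\ell^6$ by adding coordinates on which $K$ does not depend. Consider one of the functions $H(x)=b+\langle c,x\rangle$. Its \emph{head} is a set of $\ell^6$ positions with the largest $|c_j|$, and its \emph{tail} is the set of remaining positions. Define
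\[
\omega_H=\max_{j\in\text{tail}}|c_j|,\qquad V_H=\sum_j\min(c_j^2,\omega_H^2),\qquad\sigma_H=\frac{\sqrt{V_H}}{4\ell}.
\]
Note that $V_H\ge\ell^6\omega_H^2$, and that $\sigma_H=0$ exactly when $\omega_H=0$. Let $K^+=\bigcap_H\{H\ge-\sigma_H\}$.

\begin{claim}\label{cl:strip}
$\Pr[X\in K^+\setminus K]=O(\ell^{-1/2})$.
\end{claim}
\begin{proof}
The coordinates of $X$ are independent signs with means $\rho\beta_j$. We resample $X$ as follows. Put $t=\ell^2$. Take independent copies $X',X''$ of $X$, and give each position an independent uniform color in $[t]$. For $\chi\in\pmo^t$, let $X^\chi$ agree on the positions of color $a$ with $X'$ if $\chi_a=1$, and with $X''$ otherwise. For a uniform $\chi$, the point $X^\chi$ is distributed as $X$.

Let $B_a$ be the set of positions of color $a$ at which $X'$ and $X''$ differ. Positions belong to $B_a$ independently, each with probability $(1-\rho^2\beta_j^2)/(2t)\ge1/(4t)$. Conditioned on $B_1,\dots,B_t$, the bits of $X^\chi$ in these sets are independent and uniform. Flipping $\chi_a$ decreases $H(X^\chi)$ by $2Z_{H,a}$, where $Z_{H,a}=\sum_{j\in B_a}c_jX^\chi_j$.

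Fix $H$ with $\sigma_H>0$. For each $a$, the Chernoff bound gives
\[
\Pr\Big[\sum_{j\in B_a}\min(c_j^2,\omega_H^2)<\frac{V_H}{8t}\Big]\le\exp\Big(-\frac{V_H}{32t\,\omega_H^2}\Big)\le e^{-\ell^4/32}.
\]
Condition on sets $B_1,\dots,B_t$ for which none of these events occurs. The variables $Z_{H,a}$ are then independent and symmetric, with second moments at least $V_H/(8t)=2\sigma_H^2$. By Lemma~\ref{lem:fourth}, each is at least $\sigma_H$ with probability at least $1/24$. So at least $t/48$ of them are, except with probability $e^{-t/192}$. By a union bound, except with probability $e^{-\Omega(\ell^2)}$, every $H$ with $\sigma_H>0$ has at least $t/48$ colors $a$ with $Z_{H,a}\ge\sigma_H$.

Suppose that this holds and that $X^\chi\in K^+\setminus K$. Then some $H$ has $-\sigma_H\le H(X^\chi)<0$, and in particular $\sigma_H>0$. Flipping $\chi_a$ for any of its $t/48$ colors makes $H<-2\sigma_H$, and so leaves $K^+$. Thus the function $\chi\mapsto\mathbf 1[X^\chi\in K^+]$ has sensitivity at least $t/48$ at $\chi$.

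For fixed $X'$, $X''$ and colors, $X^\chi$ is affine in $\chi$, so this function is the indicator of an $e^\ell$-polytope. By Theorem~\ref{thm:kane} and Markov's inequality, its sensitivity reaches $t/48$ with probability $O(\sqrt{t\ell}/t)=O(\ell^{-1/2})$.
\end{proof}

Let $\Delta_H=\sum_{j\in\text{tail}}c_j(X_j-\ol X_j)$.

\begin{claim}\label{cl:tail}
Except with probability $e^{-\Omega(\ell^2)}$, we have $|\Delta_H|\le\sigma_H$ for every $H$.
\end{claim}
\begin{proof}
If $\omega_H=0$ then $\Delta_H=0$. Otherwise, the summands are independent, have mean zero, and are bounded by $3\omega_H/2$ in absolute value. Their total variance is at most $\rho V_H$. The exponent in Bernstein's inequality therefore has magnitude at least
\[
\frac{\sigma_H^2}{2\rho V_H+\omega_H\sigma_H}\ge\frac{\ell^{-2}/16}{2\ell^{-7}+\ell^{-4}/4}=\Omega(\ell^2).
\]
A union bound over the at most $e^\ell$ functions finishes the proof.
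\end{proof}

It remains to handle the heads. If $X\notin K^+$, let $H^*$ be the first function with $H^*(X)<-\sigma_{H^*}$. This choice depends only on $X$. By Bayes' rule,
\[
\Pr[j\in J\mid X]=\frac{\rho\,(1+\beta_jX_j)}{1+\rho\beta_jX_j}\le2\rho .
\]
So, given $X$, the set $J$ meets the head of $H^*$ with probability at most $2\rho\ell^6\le2/\ell$. If it does not, and $|\Delta_{H^*}|\le\sigma_{H^*}$, then $H^*(\ol X)=H^*(X)-\Delta_{H^*}<0$, and hence $\ol X\notin K$. Together with the two claims this gives
\[
\Pr[\ol X\in K\text{ and }X\notin K]\le O(\ell^{-1/2})+e^{-\Omega(\ell^2)}+2/\ell,
\]
which proves part (b). \qed

\section{Hardness of Spread Systems}\label{sec:systems}

We now prove Theorem~\ref{thm:systems}. In both constructions the inequalities $0\le s_i\le1$ are included without further mention.

\subsection{Proof of Theorem~\ref{thm:systems}(a)}

We use the following result of Dinur, Fischer, Kindler, Raz and Safra~\cite{DFKRS11}; see also~\cite{DHK15}.

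\begin{theorem}
For every $\eta\in(0,1)$, 3SAT has a nonadaptive PCP verifier with perfect completeness and soundness error $\sigma=2^{-(\log N)^{1-\eta}}$. It uses $O(\log N)$ random bits and makes $q=O_\eta(1)$ queries to a proof over an alphabet $\Sigma$ of size $\poly(1/\sigma)$.
\end{theorem}

Let $k$ be the number of random strings. We may assume that $k\ge N$ and that the positions $i_1(\pi),\dots,i_q(\pi)$ queried on each random string $\pi$ are distinct. There is a variable $s_{i,c}$ for each proof position $i$ and symbol $c\in\Sigma$. There is also a variable $s_{\pi,a}$ for each $\pi$ and each $a\in\Sigma^q$, and these form $W$. The inequalities are
\[
\sum_cs_{i,c}\le1,\qquad\sum_as_{\pi,a}\le1,\qquad s_{\pi,a}\le s_{i_j(\pi),a_j}\quad(j\in[q]),
\]
together with $s_{\pi,a}\le0$ whenever the verifier rejects the answers $a$ on $\pi$. The system has polynomial size. If some proof is always accepted, the indicators of its symbols and of its local views satisfy the system.

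Suppose that the formula is unsatisfiable, and that $\mu\in[0,1]^m$ satisfies each inequality up to $1/m$. Put $\theta=\sigma^{1/(q+1)}\ge1/k\ge1/m$. Call $\pi$ \emph{heavy} if $\mu_{\pi,a}\ge4\theta$ for some $a$. Such an $a$ is accepted, and $\mu_{i_j(\pi),a_j}\ge2\theta$ for all $j$.

Since $\sum_c\mu_{i,c}\le2$, we can choose a random proof with independent symbols in which position $i$ holds $c$ with probability at least $\mu_{i,c}/2$. Each heavy $\pi$ accepts it with probability at least $\theta^q$. So the fraction of heavy strings is at most $\sigma/\theta^q=\theta$. Therefore
\[
\sum_{\pi,a}\mu_{\pi,a}^2\le2\sum_\pi\max_a\mu_{\pi,a}\le2k(4\theta+\theta),
\]
and the system is $\delta$-spread with $\delta=10\theta$. \qed

\subsection{Proof of Theorem~\ref{thm:systems}(b)}

Here we obtain a polynomially small $\delta$ with polynomially many variables, at the price of subexponentially many inequalities.

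By the PCP theorem~\cite{AS98,ALMSS98}, there are constants $A_0\in\mathbb N$ and $\gamma>0$ with the following property. The input can be transformed in polynomial time into a 3CNF formula $\psi$ with $N_1=N^{A_0}$ variables and at most $N_1$ clauses, each on three distinct variables. If the input is satisfiable then so is $\psi$. Otherwise every assignment violates at least a $\gamma$ fraction of the clauses of $\psi$.

Put $t=6A_0$ and $D=t\lceil N_1^{1/t}\rceil$. Let $q$ be a prime in $[D^2,2D^2]$, so that $q=\Theta(N^{1/3})$, and put $\theta=\lceil\sqrt{Dq}\,\rceil=O(q^{3/4})$. Identify the variables of $\psi$ with distinct points $a_1,\dots,a_{N_1}$ of a grid of side $\lceil N_1^{1/t}\rceil$ in $\F_q^t$. By interpolation, each $x\in\{0,1\}^{N_1}$ extends to a polynomial $Q_x$ on $\F_q^t$ of total degree at most $D$ with $Q_x(a_i)=x_i$.

For $p\in\F_q^t$, $c\in\F_q$, $i\in[N_1]$ and $b\in\{0,1\}$, the variables and their intended values are
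\begin{equation}\label{eq:intended}
s_{p,c}=\mathbf 1[Q_x(p)=c],\qquad s_{p,c}^{i,b}=\mathbf 1[Q_x(p)=c\text{ and }x_i=b].
\end{equation}
The variables $s_{p,c}$ form $W$, and $k=q^t$. Thus $m=N^{O(1)}$. There are three kinds of inequalities.
\begin{enumerate}
\item For every $p$: $\sum_cs_{p,c}\le1$.
\item For every $p$, $c$ and clause $(x_{i_1}=b_1)\vee(x_{i_2}=b_2)\vee(x_{i_3}=b_3)$: $\ s_{p,c}\le\sum_{j=1}^3s_{p,c}^{i_j,b_j}$.
\item For every $i$, every line through $a_i$, with $I$ the set of its other $q-1$ points, and every function $\phi:I\to\F_q$:
\begin{equation}\label{eq:line}
\frac1\theta\Big(\sum_{p\in S}s_{p,\phi(p)}^{i,1}+\sum_{p\in I\setminus S}s_{p,\phi(p)}^{i,0}\Big)\le1 .
\end{equation}
\end{enumerate}
The set $S\subseteq I$ in \eqref{eq:line} is computed greedily, starting from $S=I$. Suppose that some polynomial $f$ of degree at most $D$ on the line has $f(a_i)=1$ and agrees with $\phi$ at more than $\theta$ points of $S$. Then remove those points from $S$, and repeat until no such $f$ exists. There are at most $q/\theta$ rounds. By exhaustive search, the system is built in time $q^{O(q)}$. It has $q^{O(q)}\le2^m$ inequalities.

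\medskip\noindent\emph{Satisfiable formulas.}
Let $x$ satisfy $\psi$, and assign the values \eqref{eq:intended}. Exactly $k$ variables in $W$ equal $1$, and the first two kinds of inequalities hold. Consider \eqref{eq:line}. If $x_i=1$, the second sum vanishes, and the first is at most $\theta$ because the greedy process has stopped. If $x_i=0$, the first sum vanishes. On the line, $Q_x$ differs at $a_i$ from every $f$ used in the process, and so agrees with each of them at no more than $D$ points. The second sum is therefore at most $Dq/\theta\le\theta$.

\medskip\noindent\emph{Unsatisfiable formulas.}
Let $\mu\in[0,1]^m$ satisfy each inequality up to $1/m$. For each $p\in\F_q^t$, let $\phi(p)$ maximize $\mu_{p,c}$ over $c$, and put
\[
\alpha_p=\mu_{p,\phi(p)},\qquad o_{p,i}=\min\big(\mu_{p,\phi(p)}^{i,0},\,\mu_{p,\phi(p)}^{i,1}\big).
\]
Fix $i$. Applying \eqref{eq:line} to the restriction of $\phi$ gives $\sum_{p\in I}o_{p,i}\le2\theta$ for every line through $a_i$. The sets $I$ partition $\F_q^t\setminus\{a_i\}$, so
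\begin{equation}\label{eq:overlap}
\E_p\,o_{p,i}\le\frac{2\theta}{q-1}+q^{-t}=O(q^{-1/4}).
\end{equation}
Now fix $p$, and give each $x_i$ a value $b$ that maximizes $\mu_{p,\phi(p)}^{i,b}$. This assignment violates at least a $\gamma$ fraction of the clauses. For a violated clause, the inequality of the second kind reads $\alpha_p-1/m\le\sum_{j=1}^3o_{p,i_j}$. Since all $o_{p,i}$ are nonnegative,
\[
\gamma\,(\alpha_p-1/m)\le\E_{\text{clause}}\sum_{j=1}^3o_{p,i_j}.
\]
Averaging over $p$ and using \eqref{eq:overlap} gives $\E_p\,\alpha_p=O(q^{-1/4})$. Finally, $\sum_c\mu_{p,c}\le2$ for each $p$, so for large $N$,
\[
\sum_{p,c}\mu_{p,c}^2\le2\sum_p\alpha_p=O(q^{-1/4})\,k\le q^{-1/5}k .
\]
Thus the system is $q^{-1/5}$-spread. \qed

\small
\normalsize

\appendix
\section{A Subexponential Polytope Learner}\label{app:upper}

The following is the Gaussian cap argument of~\cite{APS26}, with greedy covering in place of boosting. It is included only to show that Theorem~\ref{thm:eth} cannot hold with $c>1/2$.

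\begin{proposition}
Intersections of two halfspaces over $\pmo^n$ have a polytope learner running in time $\poly(2^{\sqrt n\log n},1/\eps)$.
\end{proposition}
\begin{proof}
By adding a constant coordinate and perturbing the thresholds, we may assume that the target halfspaces are homogeneous and that no point of the cube lies on their boundaries. We also assume that $n$ is large. Draw a sample, and let $T$ be the set of its negative points that have not yet been excluded.

We show how to find, with probability $2^{-O(\sqrt n\log n)}$, a halfspace that contains all the positive points and excludes a $2^{-O(\sqrt n\log n)}$ fraction of $T$. Success can be checked, and $|T|\le2^n$. So repetition yields a consistent $2^{O(\sqrt n\log n)}$-polytope. A union bound over such polytopes shows that a sample of size $2^{O(\sqrt n\log n)}/\eps$ suffices.

The Forster transform of~\cite{DTK23} finds, in randomized polynomial time, a subspace $V$ and an invertible linear map $F$ on $V$ with two properties. First, $T'=T\cap V$ has at least $|T|/n$ points. Second, the vectors $\tilde x=Fx/\|Fx\|$ satisfy $\E_{x\in T'}\langle w,\tilde x\rangle^2\ge1/(2n)$ for every unit $w\in V$.

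Let $w$ be the unit normal of the first target halfspace in these coordinates. At least a $1/(4n)$ fraction of $T'$ has $|\langle w,\tilde x\rangle|\ge1/(2\sqrt n)$. Negating $w$ if necessary, at least a $1/(8n)$ fraction has $\langle w,\tilde x\rangle\ge1/(2\sqrt n)$. Let $B=\{x\in T':\langle w,\tilde x\rangle\le0\}$. The points of $T'\setminus B$ are negative and lie on one side of the first halfspace, so one of the two target halfspaces excludes all of them.

Put $\alpha=(20\sqrt n\ln n)^{1/2}$, and let $\pi=2^{-O(\sqrt n\log n)}$ be the probability that a standard normal variable exceeds $\alpha$. For $g\in V$ let $C=\{x\in T':\langle g,\tilde x\rangle\ge\alpha\}$. Suppose first that $g\sim N(\alpha w,I)$. A point of $B$ lies in $C$ with probability at most $\pi$. A point with $\langle w,\tilde x\rangle\ge1/(2\sqrt n)$ does so with probability at least $\pi e^{\alpha^2/(4\sqrt n)}=\pi n^5$. So the variable $(|C|-n^3|C\cap B|)/|T'|$, which is at most $1$, has mean at least $\pi(n^4/8-n^3)\ge2\pi$. It is therefore at least $\pi$ with probability at least $\pi$.

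The algorithm draws $g\sim N(0,I)$, to polynomially many bits of precision. By Cauchy--Schwarz the same event then has probability $\Omega(\pi^2e^{-\alpha^2})$. On this event $|C|\ge\pi|T'|$ and $|C\cap B|\le|C|/n^3$. Draw $n^2$ random points from $C$. With probability $1-o(1)$ they avoid $B$, and by the $\eps$-net theorem~\cite{HW87} they meet every halfspace that contains at least half of $C$. Linear programming then finds a halfspace that contains all the positive points and none of the drawn points. This halfspace excludes at least half of $C$.
\end{proof}

\end{document}
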